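\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}

\title[Sharp eigenvalue estimates for differential forms]{Sharp eigenvalue estimates for differential forms under a curvature condition of optimal order}
\author{Claude}
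\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every degree and dimension, we bound the Weitzenb\"ock curvature term on differential forms from below by $21/2$ times the sum of the negative eigenvalues of the curvature operator. This proves a conjecture of Wink up to the value of the constant. As a consequence, the Gallot--Meyer estimate on $p$-forms and the rigidity theorems of Chow, Koh and Wu require only a lower bound for the average of the lowest $\frac2{21}p(n-p)$ eigenvalues of the curvature operator. The order $p(n-p)$ is optimal. We also show that closed orientable manifolds of dimension $n\geq482$ with $(n-2)$-positive curvature operator are real homology spheres.
\end{abstract}

\maketitle

\section{Introduction}

It is natural to ask how much curvature is needed for a sharp eigenvalue estimate and for the rigidity that comes with it. For functions, the theorems of Lichnerowicz and Obata need only a Ricci lower bound. For forms of degree $1\leq p\leq n/2$ on a closed $n$-manifold, Gallot and Meyer \cite{GM} showed that the first eigenvalue $\lambda_1^{(p)}$ of the Hodge Laplacian is at least $p(n-p+1)$ if $\R\geq\Id$. Here $\R$ is the curvature operator, which equals $\Id$ on the unit sphere.

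Let $\mu_1\leq\cdots\leq\mu_{\binom n2}$ be the eigenvalues of $\R$. For real $1\leq k\leq\binom n2$, put
\[
\sigma_k=\mu_1+\cdots+\mu_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\mu_{\lceil k\rceil}.
\]
The operator $\R$ is called $k$-positive if $\sigma_k>0$. The average $\sigma_k/k$ is nondecreasing in $k$, so the condition $\sigma_k\geq k$ becomes weaker as $k$ grows. Petersen and Wink \cite{PW} found that $\sigma_{n-p}$ controls the Weitzenb\"ock curvature term on $p$-forms. Using their estimate, Chow, Koh and Wu \cite{CKW} proved the Gallot--Meyer bound under the condition $\sigma_{n-p}\geq n-p$ and described its equality cases, with and without boundary. For $p\geq3$, Wink \cite{Wink} used the first Bianchi identity to replace $n-p$ in the pointwise estimate by $p(n-p)/(p-\varepsilon)$, for some $\varepsilon>0$ independent of $n$. He conjectured that $p(n-p)/2$ is admissible and proved this for $(n,p)=(6,3)$.

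We reach the conjectured order of magnitude. Set
\[
c_1=1,\qquad c_2=2,\qquad c_p=\min\Bigl\{p-\frac16,\frac{21}2\Bigr\}\quad(p\geq3).
\]
Our hypothesis is that, at every point,
\begin{equation}\label{eq:curvature}
\sigma_k\geq k\qquad\text{for }k=k(n,p):=\frac{p(n-p)}{c_p}.
\end{equation}
In middle degree and for $n\geq22$, this involves $n^2/42$ eigenvalues, compared with $n/2$ in \cite{PW,CKW}.

\begin{maintheorem}\label{thm:closed}
Let $n\geq3$ and $1\leq p\leq n/2$. Every closed connected manifold $(M^n,g)$ satisfying \eqref{eq:curvature} has
\[
\lambda_1^{(p)}(M,g)\geq p(n-p+1).
\]
Suppose that equality holds. Then $\R\geq\Id$. For $p=1$, $M$ is the unit sphere. For $p\geq2$, the universal cover of $M$ is either the unit sphere or a nonround Sasakian manifold diffeomorphic to $S^n$, and the latter requires $n$ odd and $p$ even.
\end{maintheorem}

The same hypothesis suffices in the presence of a boundary $\Sigma$. Let $\nu$ be the outward unit normal, and let $\kappa_1\leq\cdots\leq\kappa_{n-1}$ be the eigenvalues of $\nabla\nu$ on $T\Sigma$. We call $\Sigma$ weakly $p$-convex if $\kappa_1+\cdots+\kappa_p\geq0$ everywhere. The first absolute eigenvalue $\lambda_{1,\mathrm{abs}}^{(p)}$ is the infimum of $\int_M(|\dd\omega|^2+|\dd^*\omega|^2)$ over $p$-forms with $\int_M|\omega|^2=1$ and $\iota_\nu\omega=0$ on $\Sigma$.

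\begin{maintheorem}\label{thm:boundary}
Let $n\geq3$ and $1\leq p\leq n/2$. Every compact connected manifold $(M^n,g)$ satisfying \eqref{eq:curvature}, with nonempty smooth weakly $p$-convex boundary, has
\[
\lambda_{1,\mathrm{abs}}^{(p)}(M,g)\geq p(n-p+1).
\]
Equality holds exactly when $M$ is the unit hemisphere.
\end{maintheorem}

With $n-p$ in place of $k(n,p)$, these two statements are the main theorems of \cite{CKW}. We have $k(n,p)=n-p$ for $p\leq2$ and $k(n,p)>n-p$ for every $p\geq3$. The number $k(n,p)$ is optimal up to the factor $21/2$. Indeed, $S^p\times S^{n-p}$ and $S^p\times S^{n-p}_+$ have nonnegative curvature operator with kernel of dimension $p(n-p)$. For any $k>p(n-p)$, they satisfy $\sigma_k\geq k$ after scaling, while the volume form of $S^p$ is an eigenform with eigenvalue zero.

Both theorems rest on an algebraic inequality. For an algebraic curvature operator $R$, let $\Q(R)$ be its Weitzenb\"ock term. Let $R_-\geq0$ be its negative part, so that $-\tr R_-$ is the sum of the negative eigenvalues of $R$.

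\begin{maintheorem}\label{thm:algebraic}
Let $R$ be an algebraic curvature operator on $\mathbb R^n$. On forms of every degree,
\[
\Q(R)\geq-\frac{21}2\,(\tr R_-)\Id.
\]
On forms of degree $3\leq p\leq n/2$, we have $\Q(R)\geq-c_p(\tr R_-)\Id$, and this inequality is strict unless $R\geq0$.
\end{maintheorem}

In this formulation, the constant of \cite{PW} is $p$ and that of \cite{Wink} is $p-\varepsilon$. By the duality criterion in \cite{Wink}, Conjecture~A of that paper asserts that the constant can be taken to be $2$, and an example there shows that it cannot be smaller. We do not prove the conjecture with the constant $2$. The new point is that the constant is bounded independently of $p$ and $n$. The value $p-\frac16$, which matters only for $3\leq p\leq10$, is an explicit form of Wink's $p-\varepsilon$; for $(n,p)=(6,3)$, his constant is better.

Theorem~\ref{thm:algebraic} also gives a single condition for all degrees.

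\begin{maincorollary}\label{cor:all}
Let $\ell=n-11$ if $22\leq n<482$, and let $\ell=n-2$ if $n\geq482$. Then $\sigma_\ell\geq\ell$ implies \eqref{eq:curvature} for every $1\leq p\leq n/2$. In particular, a closed connected orientable $n$-manifold with $\ell$-positive curvature operator is a real homology sphere.
\end{maincorollary}

The homology sphere theorem was known for $\ell=\lceil n/2\rceil$ \cite{PW} and for $\ell=\lceil n/2\rceil+\varepsilon(n)$ \cite{Wink}. The value $n-2$ is the one predicted in \cite[Conjecture~B]{Wink}, so this part of that conjecture holds for $n\geq482$. The product $S^1\times S^{n-1}$ rules out every $\ell>n-1$.

The proof of the uniform bound has three steps. First, we test an eigenform of $\Q$ on the complex $p$-plane where it is largest, as in the first cousin principle of calibrated geometry \cite{Harvey}. The second variation gives the constant $2$, up to one error term $\langle R\rho,\rho\rangle$, where $\rho$ is a skew matrix of operator norm at most one. This error can be as large as a multiple of $p\tr R_-$. Second, a sum of squares compares $\Q$ of a derivative of $R$ under linear changes of frame with $\Q(R^\#)$, where $R^\#$ is Hamilton's Lie algebra square \cite{Hamilton}. Third, we integrate this comparison along a flow that shrinks $R$ to zero, and apply the first step to the integral of $R^\#$. For that operator, the Bianchi identity gives a uniform bound for the error term.

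Two of these steps have counterparts in other fields. The sum of squares is an instance of the $T_2$ condition for fermionic density matrices, which goes back to Erdahl \cite{Erdahl}. Christiansen \cite{Christiansen} used the same cancellation in anticommutators of cubic operators to estimate two-body operators. The flow is an unnormalized version of continuous operator scaling \cite{KLLR}.

For the equality cases, the strict inequality in Theorem~\ref{thm:algebraic} yields $\R\geq\Id$ directly in degree $p$. From that point on, the classification is the one in \cite{CKW}.

\section{The pointwise curvature estimate}

\subsection{Notation}

For a real or complex matrix $F$, let $\|F\|^2=\tr(F^*F)$, let $\|F\|_{\op}$ be the operator norm, and let $\widehat F$ be the extension of $F$ to the exterior algebra as a derivation. We write $\{F,G\}=FG+GF$. We identify vectors with covectors and $\Lambda^2\mathbb R^n$ with $\so(n)$, where
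\[
\langle X,Y\rangle=\tfrac12\tr(X^TY),\qquad |X|^2=\tfrac12\|X\|^2.
\]
Let $X\otimes Y$ denote the operator $Z\mapsto\langle Y,Z\rangle X$ on $\so(n)$.

Every symmetric operator on $\so(n)$ can be written as $S=\sum_\alpha\epsilon_\alpha X_\alpha\otimes X_\alpha$ with $\epsilon_\alpha=\pm1$. We do not require the $X_\alpha$ to be orthogonal. For a symmetric matrix $F$, put
\[
\begin{aligned}
\Q(S)&=-\sum_\alpha\epsilon_\alpha\widehat X_\alpha^{\,2},
&S^\#&=\frac12\sum_{\alpha,\beta}\epsilon_\alpha\epsilon_\beta[X_\alpha,X_\beta]\otimes[X_\alpha,X_\beta],\\
\Ric(S)&=-\sum_\alpha\epsilon_\alpha X_\alpha^2,
&F\cdot S&=\sum_\alpha\epsilon_\alpha\bigl(\{F,X_\alpha\}\otimes X_\alpha+X_\alpha\otimes\{F,X_\alpha\}\bigr).
\end{aligned}
\]
These expressions do not depend on the representation of $S$. For a curvature operator, $\Q$ is the Weitzenb\"ock term, and $\Q(\Id)=p(n-p)\Id$ on $p$-forms; see \cite{PW}.

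Suppose that $R=\sum_\alpha\epsilon_\alpha X_\alpha\otimes X_\alpha$ is an algebraic curvature operator. The first Bianchi identity says that the signed sum of $X_{ij}X_{kl}+X_{ik}X_{lj}+X_{il}X_{jk}$ over $X=X_\alpha$ vanishes. Contracting with $F_{ji}G_{lk}$ gives, for all complex matrices $F$ and $G$,
\begin{equation}\label{eq:bianchi}
\sum_\alpha\epsilon_\alpha\tr(X_\alpha F)\tr(X_\alpha G)
=\sum_\alpha\epsilon_\alpha\bigl(\tr(X_\alpha FX_\alpha G)-\tr(X_\alpha FX_\alpha G^T)\bigr).
\end{equation}
Taking $F$ and $G$ skew, we obtain
\begin{equation}\label{eq:bianchi-skew}
RY=-\sum_\alpha\epsilon_\alpha X_\alpha YX_\alpha\qquad(Y\in\so(n)).
\end{equation}

\subsection{Two estimates for the Weitzenb\"ock term}

Let $\omega$ be a real unit $p$-form with $\Q(S)\omega=\lambda\omega$, and let $L(\psi)=\langle\psi,\omega\rangle$, extended complex linearly to $\Lambda^p\mathbb C^n$. Since $\Q(S)$ is symmetric, every $\phi$ with $L(\phi)\neq0$ satisfies
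\begin{equation}\label{eq:weights}
\lambda=\sum_\alpha\epsilon_\alpha w_\phi(X_\alpha),\qquad\text{where}\quad w_\phi(X)=-\re\frac{L(\widehat X^2\phi)}{L(\phi)}.
\end{equation}
If $\phi$ is a unit decomposable $p$-vector, we denote by $P$ the Hermitian orthogonal projection onto its $p$-plane. For $X\in\so(n)$ and $A=(1-P)XP$, we then have
\begin{equation}\label{eq:action}
\widehat X\phi=\tr(PX)\phi+\widehat A\phi,\qquad |\widehat X\phi|^2=|\tr(PX)|^2+\|A\|^2.
\end{equation}

\begin{lemma}\label{lem:comass}
Let $S=\sum_\alpha\epsilon_\alpha X_\alpha\otimes X_\alpha$ be any symmetric operator on $\so(n)$, and let $\lambda$ be an eigenvalue of $\Q(S)$ on $p$-forms. Then there are $\rho\in\so(n)$ with $\|\rho\|_{\op}\leq1$ and a symmetric operator $W$ on $\so(n)$ with $0\leq W\leq2\Id$ such that
\[
\lambda=\langle S\rho,\rho\rangle+\tr(SW).
\]
\end{lemma}

\begin{proof}
Let $\phi=z_1\wedge\cdots\wedge z_p$, with $z_j\in\mathbb C^n$ orthonormal, maximize $|L|$ among unit decomposable $p$-vectors. Then $L(\phi)\neq0$. For any matrix $A=(1-P)AP$ and any $\zeta\in\mathbb C$, the decomposable vector
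\[
(z_1+\zeta Az_1)\wedge\cdots\wedge(z_p+\zeta Az_p)=\phi+\zeta\widehat A\phi+\tfrac12\zeta^2\widehat A^2\phi+O(|\zeta|^3)
\]
has squared norm $1+|\zeta|^2\|A\|^2+O(|\zeta|^4)$. Since the argument of $\zeta$ is arbitrary, maximality gives
\[
L(\widehat A\phi)=0,\qquad |L(\widehat A^2\phi)|\leq\|A\|^2|L(\phi)|.
\]
Decompose $\Lambda^p\mathbb C^n$ according to the number of factors in $\ker P$. The first identity says that $L$ vanishes on the summand with one such factor.

Now let $X\in\so(n)$ and $A=(1-P)XP$. The components of $\widehat X^2\phi$ with zero and two factors in $\ker P$ are $-|\widehat X\phi|^2\phi$ and $\widehat A^2\phi$, and there are none with more. By \eqref{eq:action},
\[
w_\phi(X)=|\tr(PX)|^2+\langle WX,X\rangle,\qquad
\langle WX,X\rangle:=\|A\|^2-\re\frac{L(\widehat A^2\phi)}{L(\phi)}.
\]
Since $X$ is skew-Hermitian, $2\|A\|^2\leq\|X\|^2=2|X|^2$. Hence $0\leq W\leq2\Id$. Finally, $\rho=-i(P-\overline P)$ is real and skew, $\|\rho\|_{\op}\leq1$, and $\tr(PX)=-i\langle\rho,X\rangle$. The lemma follows from \eqref{eq:weights}.
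\end{proof}

\begin{lemma}\label{lem:squares}
Let $R$ be an algebraic curvature operator and $F$ a real symmetric matrix. Then
\[
\Q\bigl((\Ric(R)+2F)\cdot R\bigr)\geq2\Q(R^\#)-2\|F\|^2\Id.
\]
\end{lemma}

\begin{proof}
For real vectors $x,y$ and real forms $\psi,\psi'$, we have
\[
\langle x\wedge\psi,y\wedge\psi'\rangle+\langle\iota_x\psi,\iota_y\psi'\rangle
=\langle x,y\rangle\langle\psi,\psi'\rangle+\langle\psi,x\wedge\iota_y\psi'-y\wedge\iota_x\psi'\rangle,
\]
and $x\wedge\iota_y$ is the derivation induced by $xy^T$. Thus, for real matrices $M_a$ and forms $\psi_a$,
\begin{equation}\label{eq:squares}
\begin{aligned}
0&\leq\sum_{i=1}^n\Bigl|\sum_aM_ae_i\wedge\psi_a\Bigr|^2+\sum_{i=1}^n\Bigl|\sum_a\iota_{M_ae_i}\psi_a\Bigr|^2\\
&=\sum_{a,b}\Bigl(\tr(M_a^TM_b)\langle\psi_a,\psi_b\rangle+\langle\psi_a,\widehat C_{ab}\psi_b\rangle\Bigr),
\end{aligned}
\end{equation}
where $C_{ab}=M_aM_b^T-M_bM_a^T$.

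Write $R=\sum_{\alpha\geq1}\epsilon_\alpha X_\alpha\otimes X_\alpha$, fix a real unit form $\omega$, and put $h(X,Y)=\langle\widehat X\omega,\widehat Y\omega\rangle$. We apply \eqref{eq:squares} with
\[
M_0=F,\quad\psi_0=\omega,\qquad M_\alpha=\epsilon_\alpha X_\alpha,\quad\psi_\alpha=\widehat X_\alpha\omega.
\]
The terms with $a=0$ or $b=0$ sum to
\begin{equation}\label{eq:linear-terms}
\|F\|^2+2\sum_\alpha\epsilon_\alpha h(\{F,X_\alpha\},X_\alpha)=\|F\|^2+\langle\Q(F\cdot R)\omega,\omega\rangle.
\end{equation}
The remaining terms sum to
\begin{equation}\label{eq:cubic-terms}
2\sum_\beta\epsilon_\beta h(RX_\beta,X_\beta)
+\sum_{\alpha,\beta}\epsilon_\alpha\epsilon_\beta\bigl\langle\omega,\widehat X_\alpha[\widehat X_\alpha,\widehat X_\beta]\widehat X_\beta\omega\bigr\rangle.
\end{equation}
Any three operators satisfy $xzy-yzx=[x,z]y+z[x,y]+[z,y]x$. We apply this to the skew operators $x=\widehat X$, $y=\widehat Y$ and $z=[x,y]$. Since $(xzy)^T=-yzx$, we find
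\[
2\bigl\langle\omega,\widehat X[\widehat X,\widehat Y]\widehat Y\omega\bigr\rangle
=-h([X,[X,Y]],Y)-h([X,Y],[X,Y])-h([Y,[Y,X]],X).
\]
Moreover, \eqref{eq:bianchi-skew} gives
\[
\sum_\alpha\epsilon_\alpha[X_\alpha,[X_\alpha,Y]]=-\{\Ric(R),Y\}+2RY.
\]
The terms $h(RX_\beta,X_\beta)$ therefore cancel, and \eqref{eq:cubic-terms} equals
\[
\tfrac12\langle\Q(\Ric(R)\cdot R)\omega,\omega\rangle-\langle\Q(R^\#)\omega,\omega\rangle.
\]
Adding \eqref{eq:linear-terms} and multiplying by two proves the lemma.
\end{proof}

\subsection{The uniform estimate}

Fix an algebraic curvature operator $R\neq0$ and put $m=\tr R_-$. By the spectral theorem, we can write $R=\sum_\alpha\epsilon_\alpha X_\alpha(0)\otimes X_\alpha(0)$ with $\sum_{\epsilon_\alpha=-1}|X_\alpha(0)|^2=m$. Let the skew matrices $X_\alpha$ evolve by
\begin{equation}\label{eq:flow}
\dot X_\alpha=-\{D,X_\alpha\},\qquad D=D_++D_-,\qquad D_\pm=\sum_{\epsilon_\alpha=\pm1}X_\alpha^TX_\alpha.
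\end{equation}
We have $\frac{d}{dt}|X_\alpha|^2=-2\tr(DX_\alpha^TX_\alpha)\leq0$, so the solution exists for all $t\geq0$. Also,
\begin{equation}\label{eq:riccati}
\dot D=-2D^2-2\sum_\alpha X_\alpha^TDX_\alpha\leq-2D^2.
\end{equation}
The largest eigenvalue $\delta$ of $D$ is locally Lipschitz and satisfies $\dot\delta\leq-2\delta^2$ almost everywhere. Hence
\begin{equation}\label{eq:decay}
\|D(t)\|_{\op}\leq\frac1{2t}.
\end{equation}
In particular, $X_\alpha(t)=O(t^{-1/2})$ as $t\to\infty$, which justifies the improper integrals below. Integrating the derivative of $\sum_{\epsilon_\alpha=-1}|X_\alpha|^2$ gives
\begin{equation}\label{eq:dissipation}
\int_0^\infty\tr(DD_-)\,dt=\frac m2.
\end{equation}

Put $R_t=\sum_\alpha\epsilon_\alpha X_\alpha(t)\otimes X_\alpha(t)$. Then
\begin{equation}\label{eq:Rt}
\dot R_t=-D\cdot R_t,\qquad D=\Ric(R_t)+2D_-.
\end{equation}
If $\dot\gamma=-D\gamma$ and $\gamma(0)=1$, then $\gamma$ is invertible and $X_\alpha(t)=\gamma X_\alpha(0)\gamma^T$. Thus $R_t$ is an algebraic curvature operator congruent to $R$.

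The next lemma controls the error term of Lemma~\ref{lem:comass} along the flow.

\begin{lemma}\label{lem:error}
If $\rho\in\so(n)$ and $\|\rho\|_{\op}\leq1$, then
\[
2\int_0^\infty\langle R_t^\#\rho,\rho\rangle\,dt\geq-(2+2\sqrt5)\,m.
\]
\end{lemma}

\begin{proof}
The $X_\alpha(t)$ need not remain orthogonal, so we also use the spectral negative part $N=(R_t)_-$. At a given time, choose an orthonormal eigenbasis $\Xi_a$ of $R_t$ with eigenvalues $r_a$. The index $b$ will run over the negative eigenvalues. Put $Y_b=|r_b|^{1/2}\Xi_b$, so that $N=\sum_bY_b\otimes Y_b$, and define
\[
u=\sum_b\tr(Y_b^TDY_b)=\sum_{\alpha,b}\|X_\alpha Y_b\|^2,\qquad Z_\alpha=\sum_bY_bX_\alpha Y_b.
\]
Both quantities depend on the $Y_b$ only through $N$, and they are linear in $N$.

We first compute $\dot N$. The rank and signature of $R_t$ are constant. Locally in $t$, we therefore have $N=f(R_t)$ for a smooth function $f$ that equals $-x$ near the negative eigenvalues and vanishes near $[0,\infty)$. In particular, $N$ is smooth in $t$. Let $H$ be the symmetric operator $Y\mapsto\{D,Y\}$, so that $\dot R_t=-HR_t-R_tH$. In the eigenbasis, $\dot N$ is obtained by multiplying the entries of $\dot R_t$ by the divided differences of $f$ \cite[Theorem~V.3.3]{Bhatia}. The entries between two nonnegative eigenvalues vanish, and
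\[
\dot N_{ab}=\begin{cases}
(r_a+r_b)H_{ab},&r_a<0,\\[3pt]
|r_b|\dfrac{r_a+r_b}{r_a-r_b}H_{ab},&r_a\geq0.
\end{cases}
\]
Equivalently,
\begin{equation}\label{eq:Ndot}
\dot N=\sum_b(Y_b'\otimes Y_b+Y_b\otimes Y_b'),\qquad
Y_b':=\sum_a\frac{r_a+r_b}{|r_a|+|r_b|}\langle HY_b,\Xi_a\rangle\Xi_a.
\end{equation}
The fractions have absolute value at most one and equal $-1$ for $a=b$. Thus $\|Y_b'\|\leq\|HY_b\|\leq2\|DY_b\|$ and $\tr\dot N=-2\sum_b\langle HY_b,Y_b\rangle=-2u$. Since $N\to0$,
\begin{equation}\label{eq:u}
\int_0^\infty u\,dt=\frac m2.
\end{equation}

Set $K_b=Y_b'-DY_b$ and $v=\sum_b\|K_b\|^2$. By \eqref{eq:riccati} and \eqref{eq:Ndot},
\[
\dot u\leq2\sum_b\tr\bigl((Y_b')^TDY_b\bigr)-2\sum_b\|DY_b\|^2.
\]
Expanding $v$ and using \eqref{eq:decay}, we obtain
\[
v\leq\sum_b\bigl(\|Y_b'\|^2-\|DY_b\|^2\bigr)-\dot u\leq3\sum_b\|DY_b\|^2-\dot u\leq\frac{3u}{2t}-\dot u.
\]
Since $u=O(t^{-2})$, integration by parts gives
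\begin{equation}\label{eq:v}
\int_0^\infty2t\,v\,dt\leq5\int_0^\infty u\,dt=\frac{5m}2.
\end{equation}

Next, we estimate the integrand of the lemma at a fixed time. For symmetric operators $S,S'$ on $\so(n)$, let $\B(S,S')=\tr(S\ad_\rho S'\ad_\rho^T)$. This symmetric bilinear form satisfies
\[
\B(X\otimes X,Y\otimes Y)=\langle[X,Y],\rho\rangle^2=\bigl(\tr(XY\rho)\bigr)^2.
\]
Hence $\B(R_t,R_t)=2\langle R_t^\#\rho,\rho\rangle$. Since $R_t+N\geq0$, we have $\B(R_t+N,R_t+N)\geq0$, that is,
\begin{equation}\label{eq:B}
-2\langle R_t^\#\rho,\rho\rangle\leq2\B(R_t,N)+\B(N,N).
\end{equation}
The operator $\ad_\rho$ has norm at most two. By \eqref{eq:bianchi-skew},
\[
\B(N,N)\leq4\tr(N^2)=-4\sum_b\langle R_tY_b,Y_b\rangle\leq2\sum_{\alpha,b}|\tr(X_\alpha Y_bX_\alpha Y_b)|\leq2u.
\]
Applying \eqref{eq:bianchi} with $F=G=Y_b\rho$ gives
\[
\B(R_t,N)=\sum_{\alpha,b}\epsilon_\alpha\tr\bigl((X_\alpha Y_b\rho)^2\bigr)-J\leq u+|J|,\qquad
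J:=\sum_\alpha\epsilon_\alpha\tr(Z_\alpha\rho X_\alpha\rho).
\]
Thus \eqref{eq:B} yields
\begin{equation}\label{eq:integrand}
-2\langle R_t^\#\rho,\rho\rangle\leq4u+2|J|.
\end{equation}

It remains to bound $J(t)$, which we do in terms of later times. Fix $t>0$ and put $G_\alpha=\epsilon_\alpha\rho X_\alpha(t)\rho$. These matrices are skew, and $\sum_\alpha G_\alpha G_\alpha^T\leq\frac1{2t}$ by \eqref{eq:decay}. At a time $s\geq t$, equations \eqref{eq:flow} and \eqref{eq:Ndot} give
\[
\dot Z_\alpha=\sum_b\bigl(Y_bX_\alpha K_b-(Y_bX_\alpha K_b)^T\bigr).
\]
By Cauchy--Schwarz,
\[
\Bigl|\sum_\alpha\tr(\dot Z_\alpha(s)G_\alpha)\Bigr|
\leq2\Bigl(\sum_{\alpha,b}\|Y_bX_\alpha\|^2\Bigr)^{1/2}\Bigl(\sum_{\alpha,b}\|K_bG_\alpha\|^2\Bigr)^{1/2}
\leq2\sqrt{\frac{u(s)v(s)}{2t}}.
\]
Since $Z_\alpha(s)\to0$, the integral of the right-hand side over $s\geq t$ bounds $|J(t)|$. Exchanging the order of integration and using \eqref{eq:u} and \eqref{eq:v}, we find
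\[
\int_0^\infty|J|\,dt\leq2\int_0^\infty\sqrt{2s\,u(s)v(s)}\,ds\leq2\sqrt{\frac m2\cdot\frac{5m}2}=\sqrt5\,m.
\]
Integrating \eqref{eq:integrand} completes the proof.
\end{proof}

\begin{proposition}\label{prop:uniform}
Every algebraic curvature operator satisfies $\Q(R)\geq-(6+2\sqrt5)(\tr R_-)\Id$ on forms of every degree.
\end{proposition}

\begin{proof}
We may assume $R\neq0$. Let $S=2\int_0^\infty R_t^\#\,dt$. By \eqref{eq:Rt} and Lemma~\ref{lem:squares} with $F=D_-$,
\begin{equation}\label{eq:integrated}
\Q(R)=\int_0^\infty\Q(D\cdot R_t)\,dt\geq\Q(S)-2\Bigl(\int_0^\infty\tr(D_-^2)\,dt\Bigr)\Id.
\end{equation}
Apply Lemma~\ref{lem:comass} to the lowest eigenvalue of $\Q(S)$ on $p$-forms, obtaining $\rho$ and $W$. Since $0\leq W\leq2\Id$ and $|[X,Y]|^2\leq2\|XY\|^2$, we have
\[
2\tr(R_t^\#W)\geq-4\sum_{\epsilon_\alpha=1,\ \epsilon_\beta=-1}|[X_\alpha,X_\beta]|^2\geq-8\tr(D_+D_-).
\]
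Together with Lemma~\ref{lem:error} and \eqref{eq:integrated}, this bounds the lowest eigenvalue of $\Q(R)$ from below by
\[
-(2+2\sqrt5)m-\int_0^\infty\bigl(8\tr(D_+D_-)+2\tr(D_-^2)\bigr)\,dt.
\]
The integral is at most $4m$ by \eqref{eq:dissipation}.
\end{proof}

\subsection{The estimate in low degrees}

We follow the strategy of \cite{Wink}. The estimate of \cite{PW} can be improved unless the form is close to the real part of a complex volume form, and near such a form one can modify the weights by the Bianchi identity. Using the weights \eqref{eq:weights} leads to a gain that is independent of $p$ and $n$.

\begin{proposition}\label{prop:low}
Let $3\leq p\leq n/2$, and let $R$ be an algebraic curvature operator with $R_-\neq0$. Every eigenvalue $\lambda$ of $\Q(R)$ on $p$-forms satisfies $\lambda>-(p-\frac16)\tr R_-$.
\end{proposition}

\begin{proof}
Write $R=\sum_\alpha\epsilon_\alpha X_\alpha\otimes X_\alpha$ with the $X_\alpha$ orthogonal. It suffices to find a quadratic form $w$ and a constant $c<p-\frac16$ such that
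\begin{equation}\label{eq:goal}
\lambda=\sum_\alpha\epsilon_\alpha w(X_\alpha),\qquad 0\leq w(X)\leq c|X|^2.
\end{equation}
Let $\omega$ and $L$ be as in \eqref{eq:weights}. Call a decomposable $p$-vector isotropic if its plane is orthogonal to the conjugate plane. Let $\phi$ maximize $|L|$ among unit isotropic $p$-vectors, and put $a=2|L(\phi)|^2$. The component of $\omega$ orthogonal to $\phi$ and $\overline\phi$ has squared norm $1-a$.

Suppose first that $a<\frac56$, and take $w(X)=|\widehat X\omega|^2$. Given $X$, choose a unitary basis consisting of pairs $z_j,\overline z_j$, together with one real vector in $\ker X$ if $n$ is odd, such that $Xz_j=ix_jz_j$. Then $|X|^2=\sum_jx_j^2$. Each monomial of degree $p$ in this basis has a weight $\xi\in\{0,\pm1\}^{\lfloor n/2\rfloor}$, where $\xi_j$ is the number of factors $z_j$ minus the number of factors $\overline z_j$. If $\pi_\xi$ is the squared norm of the component of $\omega$ of weight $\xi$, then
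\[
w(X)=\sum_\xi\pi_\xi\langle\xi,x\rangle^2.
\]
The matrices $\sum_\xi\pi_\xi\xi\xi^T$ and $(\langle\xi,\eta\rangle\pi_\eta)_{\xi,\eta}$ have the same nonzero eigenvalues. Hence
\[
w(X)\leq|X|^2\max_\xi\sum_\eta|\langle\xi,\eta\rangle|\,\pi_\eta.
\]
We have $|\langle\xi,\eta\rangle|\leq p-1$ unless $\eta=\pm\xi$ has $p$ nonzero entries. In that case, each of the two weight spaces is spanned by one isotropic monomial, so $\pi_\xi+\pi_{-\xi}\leq a$. Thus \eqref{eq:goal} holds with $c=p-1+a$.

Suppose now that $a\geq\frac56$. Put $\Pi=1-P-\overline P$, and give the images of $P$, $\Pi$ and $\overline P$ the grades $1$, $0$ and $-1$. Write $X\in\so(n)$ as $X=U+V$ with $U,V\in\so(n,\mathbb C)$, where $U$ lowers the grade and $V$ does not. Then $UP=A=(1-P)XP$ and $\widehat V\phi=\tr(PX)\phi$.

The group $SO(n,\mathbb C)$ preserves isotropic $p$-vectors. The first variation at $\phi$ therefore gives $L(\psi)=\langle\psi,\phi\rangle L(\phi)$ for all $\psi=\widehat Y\phi$ with $Y\in\so(n,\mathbb C)$, where the Hermitian product is linear in $\psi$. The vector
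\[
\widehat X^2\phi-\widehat U^2\phi=[\widehat V,\widehat X]\phi+\tr(PX)(\widehat X+\widehat U)\phi
\]
is of this form. The components of $\widehat U^2\phi$ have grades between $p-4$ and $p-2$. Since $p\geq3$, they are orthogonal to $\phi$ and $\overline\phi$. By \eqref{eq:action}, it follows that
\begin{equation}\label{eq:isotropic}
w_\phi(X)=|\tr(PX)|^2+\|A\|^2-q(X),\qquad |q(X)|\leq\sqrt{\frac{2(1-a)}a}\,|\widehat U^2\phi|,
\end{equation}
where $q(X)=\re\bigl(L(\widehat U^2\phi)/L(\phi)\bigr)$.

We have the orthogonal decomposition $\widehat U^2\phi=\widehat A^2\phi+\widehat{UA}\phi$. The singular value decomposition of $A$ gives $|\widehat A^2\phi|^2=2\|A\|^4-2\|A^*A\|^2$. With $A_0=\Pi A$, we have $UA=-A_0^TA_0$, and hence $\|UA\|\leq\|A_0^*A_0\|\leq\|A^*A\|$. Consequently,
\[
|\widehat U^2\phi|^2\leq2\|A\|^4,\qquad |q(X)|\leq\frac2{\sqrt5}\|A\|^2\leq\frac9{10}\|A\|^2.
\]

Finally, \eqref{eq:bianchi} with $F=G=P$ shows that $\sum_\alpha\epsilon_\alpha\theta(X_\alpha)=0$ for
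\[
\theta(X)=|\tr(PX)|^2-\|PXP\|^2+\|\overline PXP\|^2.
\]
Take $w=w_\phi-\frac1{10}\theta$. Since $\|\overline PXP\|\leq\|A\|$ and $|\tr(PX)|^2\leq p\|PXP\|^2$, equation \eqref{eq:isotropic} gives
\[
0\leq w(X)\leq\frac{9p+1}{10}\|PXP\|^2+2\|A\|^2\leq\frac{9p+1}{10}\|XP\|^2.
\]
Moreover, $2\|XP\|^2=\|XP\|^2+\|X\overline P\|^2\leq2|X|^2$. Thus \eqref{eq:goal} holds with $c=\frac{9p+1}{10}\leq p-\frac15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
If $R\geq0$, then $\Q(R)\geq0$ by its definition. Otherwise, apply Propositions~\ref{prop:uniform} and~\ref{prop:low}, noting that $6+2\sqrt5<21/2$.
\end{proof}

\section{The eigenvalue estimate and its equality case}

\begin{lemma}\label{lem:pointwise}
Let $3\leq p\leq n/2$, and suppose that \eqref{eq:curvature} holds at a point. Then
\[
\langle\Q(\R)\omega,\omega\rangle\geq p(n-p)|\omega|^2
\]
for every $p$-form at that point. If equality holds for some $\omega\neq0$, then $\R\geq\Id$ there.
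\end{lemma}

\begin{proof}
Put $k=k(n,p)$, $\mu=\mu_{\lceil k\rceil}$ and $R=\R-\mu\Id$. Then $R$ is an algebraic curvature operator with $\tr R_-=k\mu-\sigma_k$. Since $p(n-p)=c_pk$, Theorem~\ref{thm:algebraic} gives, for $|\omega|=1$,
\[
\langle\Q(\R)\omega,\omega\rangle\geq c_pk\mu-c_p(k\mu-\sigma_k)=c_p\sigma_k\geq p(n-p).
\]
The first inequality is strict unless $R\geq0$. In that case, $\mu_1=\mu\geq\sigma_k/k\geq1$.
\end{proof}

\begin{proposition}\label{prop:spectral}
Let $3\leq p\leq n/2$. Let $(M^n,g)$ be compact and connected, satisfy \eqref{eq:curvature}, and have empty or weakly $p$-convex boundary $\Sigma$. Then the first eigenvalue $\lambda$ on $p$-forms, with absolute boundary conditions if $\Sigma\neq\emptyset$, is at least $p(n-p+1)$. Equality implies $\R\geq\Id$ on $M$.
\end{proposition}

\begin{proof}
We use the integral identity \cite[Lemma~2.1]{CKW}. Its twistor term is nonnegative, and so is its boundary term when $\Sigma$ is weakly $p$-convex. Dropping both gives
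\[
\int_M\Bigl(\frac p{p+1}|\dd\omega|^2+\frac{n-p}{n-p+1}|\dd^*\omega|^2\Bigr)\geq\int_M\langle\Q(\R)\omega,\omega\rangle
\]
for every smooth $p$-form with $\iota_\nu\omega=0$ on $\Sigma$. Let $\omega$ be a first eigenform. Since $p\leq n-p$, Lemma~\ref{lem:pointwise} yields
\[
\frac{n-p}{n-p+1}\,\lambda\int_M|\omega|^2\geq\int_M\langle\Q(\R)\omega,\omega\rangle\geq p(n-p)\int_M|\omega|^2.
\]
This proves the estimate. If $\lambda=p(n-p+1)$, then equality holds in Lemma~\ref{lem:pointwise} at every point, so $\R\geq\Id$ wherever $\omega\neq0$. By unique continuation \cite{Aronszajn}, these points are dense in $M$. Hence $\R\geq\Id$ everywhere.
\end{proof}

\section{Rigidity and vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
For $p\leq2$, we have $k(n,p)=n-p$, and the statement is the theorem of \cite{CKW} for closed manifolds. For $p\geq3$, Proposition~\ref{prop:spectral} gives the estimate and shows that equality forces $\R\geq\Id$. In that case, $\sigma_{n-p}\geq n-p$ and $\lambda_1^{(p)}=p(n-p+1)$. The same theorem of \cite{CKW} then applies and gives the stated description of the universal cover.
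\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Again, the case $p\leq2$ is contained in \cite{CKW}. For $p\geq3$, Proposition~\ref{prop:spectral} gives the estimate, and equality forces $\R\geq\Id$, hence $\sigma_{n-p}\geq n-p$. Under this condition and weak $p$-convexity, it is shown in \cite{CKW} that $\lambda_{1,\mathrm{abs}}^{(p)}=p(n-p+1)$ if and only if $M$ is the unit hemisphere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Since $\sigma_k/k$ is nondecreasing, the first assertion follows once we show that $k(n,p)\geq\ell$ for all $1\leq p\leq n/2$.

For $11\leq p\leq n/2$, we have $k(n,p)\geq\frac{22}{21}(n-11)$. This is at least $n-11$, and it is at least $n-2$ when $n\geq200$. For $p\leq10$, we have $k(n,p)\geq n-p$, which settles the case $\ell=n-11$ and the degrees $p\leq2$. Finally, for $3\leq p\leq10$ and $n\geq482$,
\[
p(n-p)-\Bigl(p-\frac16\Bigr)(n-2)=\frac{n-2}6-p(p-2)\geq0,
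\]
so $k(n,p)\geq n-2$.

If $M$ is closed and $\R$ is $\ell$-positive, we can scale the metric so that $\sigma_\ell\geq\ell$. By Theorem~\ref{thm:closed}, there are no nonzero harmonic $p$-forms for $1\leq p\leq n/2$. The Hodge theorem and Poincar\'e duality complete the proof.
\end{proof}

\end{document}
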